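\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\G}{\mathcal G}
\newcommand{\Fav}{\operatorname{Fav}}
\newcommand{\proj}{\operatorname{proj}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Buffon's needle and self-similar sets]{Buffon's needle and
self-similar sets:\\ a short proof, with a power estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Place $L$ discs of radius $1/L$, with non-collinear centers, in the unit
disc, and let $\G_n$ be the $n$-th generation of the self-similar set they
define. Bond and Volberg proved that the Favard length of $\G_n$ is at most
$Ce^{-\epsilon_0\sqrt{\log n}}$. We give a short, self-contained proof. It
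uses no information about zeros or small values of exponential sums, no
complex analysis and no Diophantine approximation. Instead we compare the
masses of two thin strips as the needle turns. All losses are polynomial, so
the argument gives the stronger estimate $\Fav(\G_n)\le Cn^{-p}$ for every
such set.
\end{abstract}
\maketitle

\section{Introduction}

The \textbf{Favard length} of a compact set $F\subset\C$ is
$$
\Fav(F)=\frac1\pi\int_0^\pi|\proj_\theta F|\,d\theta,\qquad
\proj_\theta z=\operatorname{Re}(e^{-i\theta}z).
$$
Suitably normalized, it is the probability that Buffon's needle, a random
line passing near $F$, hits $F$.

Fix $L$ closed discs of radius $1/L$ in the closed unit disc $\mathbb D$,
with centers $b_1,\dots,b_L$. Let $S_i(z)=b_i+z/L$, and let $\G_n$ be the
union of the $L^n$ discs $S_{i_1}\circ\dots\circ S_{i_n}(\mathbb D)$. These
sets decrease to a self-similar set $\G$. We assume that the centers are not
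all on one line, since otherwise $\G$ could be a segment. In particular
$L\ge3$. The assumption is automatic when the discs are disjoint, but we
allow them to overlap.

How fast does $\Fav(\G_n)$ tend to zero? The first rates, which were very
slow, are due to Peres and Solomyak \cite{PS} and Tao \cite{T}. Nazarov,
Peres and Volberg \cite{NPV} found a power estimate for the four-corner set,
and Marshall and Uriarte-Tuero \cite{MU} have recently determined the rate
for that set up to logarithms. Power estimates are also known for the
Sierpinski gasket \cite{BV}, for $L=4$ \cite{BLV}, and for product sets under
arithmetic hypotheses \cite{LZ,BLV,M}. For a general configuration, Bond and
Volberg \cite[Theorem 1]{BV} proved
\begin{equation}\label{BVbound}
\Fav(\G_n)\le Ce^{-\epsilon_0\sqrt{\log n}}.
\end{equation}
This is still the general bound quoted in \cite{MU}, and we know of no other
proof of it.

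The method of \cite{NPV,BV}, surveyed in \cite{L}, studies the function
$f_{n,\theta}$ that counts the discs of $\G_n$ lying over a point. One shows
that a large $L^2$ norm of this function forces later projections to be
short, and then that the norm is large in most directions. The second step
needs a \emph{lower} bound for a product of exponential sums, and the zeros
of the factors are the obstacle. In \cite{BV} it is overcome by splitting the
product into three ranges of frequencies and using Salem's trick, a lemma of
Carleson embedding type, the Tur\'an--Nazarov inequality, Blaschke products,
and a count of rational approximations to the slope.

We keep the two steps, but carry out the second one in physical space. The
only estimate for exponential sums that remains is an upper bound on average,
which follows from periodicity, and none of the devices just listed is
needed. The first step, which takes two sections of \cite{BV}, is done with
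one stopping time. Our tools are Plancherel's theorem, the inequalities of
H\"older and Chebyshev, and the covering lemma for intervals. Since the zeros
were responsible for the square root in \eqref{BVbound}, the simpler proof
also gives more.

\begin{theorem}\label{main}
There are $C,p>0$, depending only on the $L$ discs, such that
$$
\Fav(\G_n)\le Cn^{-p}\qquad\text{for all }n\ge1.
$$
In particular, \eqref{BVbound} holds for all $n\ge1$.
\end{theorem}

Everything is proved below, but several ideas are borrowed.
Theorem~\ref{comb} is a form of the combinatorial argument of \cite{NPV}.
Marshall \cite{M} obtains the $L^2$ bound from a similar self-improving
inequality, and stopping at the first large stack is central in \cite{MU}.
Lemma~\ref{smooth} is a case of a known principle: self-similar measures have
Fourier decay off a sparse set of frequencies, so convolving with them gains
smoothness \cite{Ka,Ts,SS,MS}. The estimate of the medium frequencies in
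\cite{BV} belongs to the same family. Freezing the direction on a short
interval is the usual linearization, as in \cite{Ka,HS}, and $L^1$ increments
between scales are used for other projection problems in \cite{ARW,JS}. The
comparison of two strips was suggested by the rigidity of tilings of the line
\cite{Ke,LW}.

\section{Definitions and sketch of the proof}

Constants $c,C>0$ depend only on the $L$ discs and may change from line to
line. For a word $w=w_1\dots w_n$ in the letters $1,\dots,L$, write $|w|=n$
and
$$
I_w=\proj_\theta\big(S_{w_1}\circ\dots\circ S_{w_n}(\mathbb D)\big),\qquad
f_n=f_{n,\theta}=\sum_{|w|=n}\chi_{I_w}.
$$
Then $|I_w|=2L^{-|w|}$, $\int f_n=2$ and $f_{n+1}\le Lf_n$.

The following sketch is only a guide. Let $N$ be a large power of $K$, and
call $\theta$ exceptional if $\|f_{N,\theta}\|_2^2\lesssim K$. In the other
directions the projections soon have length at most $C/K$
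(Section~\ref{sec:comb}). In a typical exceptional direction two things
happen.

First, the projected measure is nearly flat at most scales, because $N$
scales share a total energy $K$. Second, a needle through a typical point of
the set meets the set only near that point. The reason is that overlaps
between projections of distant discs go on increasing the $L^2$ norm in every
later generation.

Now draw parallel needles through three points of $\G$ that form a small copy
of the triangle $b_1b_2b_3$. By the first fact, the masses of the strips
between the needles are proportional to their widths. By the second, the
masses hardly change when the needles turn about the three points. But the
ratio of the widths does change. So there can be only few exceptional
directions (Section~\ref{sec:an}).

\section{The analytic part}\label{sec:an}

\subsection{The setup}

Fix three non-collinear centers. The directions fall into three arcs,
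according to which of the three projects between the other two. We work on
one arc and number these centers $b_1,b_2,b_3$, with $b_3$ in the middle.
Write $b_i-b_1=x_i(b_2-b_1)+y_i(b_3-b_1)$ and $a_i=(x_i,y_i)\in\R^2$, so that
$$
a_1=(0,0),\qquad a_2=(1,0),\qquad a_3=(0,1).
$$
Put $\kappa=\proj_\theta(b_2-b_1)$ and
$t=\proj_\theta(b_3-b_1)/\kappa\in[0,1]$. Then
\begin{equation}\label{chart}
\proj_\theta(b_i-b_1)=\kappa\,\pi_ta_i,\qquad\text{where }\pi_t(x,y)=x+ty.
\end{equation}
Here $c\le|\kappa|\le2$, and $\kappa^2|dt/d\theta|$ is twice the area of the
triangle $b_1b_2b_3$. So we may measure sets of directions by $dt$. On $\R^2$
we use the norm $|(x,y)|=|x|+|y|$, for which $|\pi_tz|\le|z|$. Let
$D=\max|a_i-a_{i'}|\ge1$.

Let $\omega=(\omega_1,\omega_2,\dots)$ be independent, uniformly distributed
letters, and let $Z=\sum_{k\ge1}L^{-k}a_{\omega_k}$. Let $\omega',Z'$ be an
independent copy. Put $Y=Z-Z'$, and let $Y_j$ be the sum of the first $j$
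terms of the series for $Y$. The norms of the remaining terms add up to at
most $DL^{-j}$. Define
$$
\Lambda(s)=\max(1-|s|,0),\qquad\Lambda_k(s)=L^k\Lambda(L^ks),\qquad
Q_k(t)=\E\,\Lambda_k(\pi_tY).
$$
The energy $Q_k$ will stand in for $\|f_k\|_2^2$. The first $k$ letters of
$\omega$ and $\omega'$ agree with probability $L^{-k}$, and given this, $Y$
is distributed as $L^{-k}Y$. Hence, for $l\ge k$,
\begin{equation}\label{incr}
Q_l(t)-Q_{l-k}(t)=\E\big[\Lambda_l(\pi_tY);\
\omega_1\dots\omega_k\ne\omega'_1\dots\omega'_k\big].
\end{equation}
In particular $Q_l$ increases with $l$. For $K\ge1$ and an integer $N$, the
set of \textbf{exceptional directions} is
$$
\Theta=\{t\in[0,1]:Q_N(t)\le K\}.
$$
If $k$ is the largest integer with $L^{-k}\ge2\delta$, then
$\chi_{[-\delta,\delta]}\le4L\delta\Lambda_k$. Therefore
\begin{equation}\label{near}
\Prob(|\pi_tY|\le\delta)\le CK\delta
\qquad(t\in\Theta,\ \delta\ge L^{-N}).
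\end{equation}

This section is devoted to the following theorem.

\begin{theorem}\label{exc}
There is a constant $d$ such that for every large $K$ one can choose
$N\le K^d$ with $|\Theta|\le C/K$.
\end{theorem}

We deduce it from the next proposition, which improves \eqref{near} for pairs
of points that are far apart in the plane.

\begin{prop}\label{farprop}
There is a constant $\alpha\in(0,1)$ with the following property. Let $M$ be
a positive integer and $N=M^2$. Then there is a set $\Theta'\subset\Theta$
with $|\Theta\setminus\Theta'|\le C/K$ such that, for $\delta\ge L^{-M}$ and
$0<\lambda\le M$,
\begin{equation}\label{far}
\int_{\Theta'}\Prob\big(|\pi_tY|\le\delta,\ |Y|\ge\lambda\delta\big)\,dt
\le CK^2\lambda^{-\alpha}\delta.
\end{equation}
\end{prop}

\subsection{Reduction of Theorem \ref{exc} to Proposition \ref{farprop}}
\label{sec:red}

We take
$$
R=K^{3/\alpha},\qquad\tau=(K^2R)^{-4/\alpha},\qquad
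M=\lceil K^6\tau^{-2}\rceil,\qquad N=M^2.
$$
Thus $N$ is at most a fixed power of $K$.

Let $X=Z+(L^{-N}U,0)$, where $U$ is uniform on $[0,1]$ and independent of
$\omega$. Let $\nu$ be the law of $X$ and $\Sigma$ its support. Then $\pi_tX$
has a density $\varphi_t$ with $\|\varphi_t\|_2^2=Q_N(t)$. The difference
$X-X'$ of two independent copies is within $L^{-N}$ of $Y$, so \eqref{near}
and \eqref{far} hold for $X-X'$ as well, with a larger $C$. Fixing the first
$k\le N$ letters gives a piece of $\Sigma$ of diameter at most $2DL^{-k}$ and
mass at least $L^{-k}$. So
\begin{equation}\label{reg}
\nu\{z':|z'-z|\le s\}\ge cs\qquad(z\in\Sigma,\ 2DL^{-N}\le s\le1).
\end{equation}

\medskip\noindent\textbf{Choice of a scale.}
For $h=L^{-j}$ consider the masses of two strips:
$$
A_t(z)=\nu\{z':0\le\pi_t(z'-z)\le h\},\qquad
B_t(z)=\nu\{z':0\le\pi_t(z'-z)\le th\}.
$$
Put $\psi=\chi_{[-t,0]}-t\chi_{[-1,0]}$ and $\psi_j(s)=L^j\psi(L^js)$. Then
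$$
B_t(z)-tA_t(z)=h\,(\varphi_t*\psi_j)(\pi_tz),
$$
and so $\E|B_t(X)-tA_t(X)|\le h\|\varphi_t\|_2\|\varphi_t*\psi_j\|_2$. Since
$\int\psi=0$, we have $|\widehat\psi(\xi)|\le C\min(|\xi|,|\xi|^{-1})$, and
Plancherel's theorem gives $\sum_j\|\varphi_t*\psi_j\|_2^2\le CK$ for
$t\in\Theta$. Integrating in $t$ and averaging over $1\le j\le M/2$, we find
one such $j$ for which
\begin{equation}\label{flat}
\int_\Theta\E|B_t(X)-tA_t(X)|\,dt\le CKM^{-1/2}h\le C\tau h/K^2.
\end{equation}
Fix this $j$ and $h$. The smallest width used below is
$\tau^{3/2}h\ge M^{-1}L^{-M/2}\ge L^{-M}$, so \eqref{near} and \eqref{far}
will apply.

\medskip\noindent\textbf{Good pairs.}
When the needle through $z$ turns a little, its part near $z$ stays in the
cone
$$
\Gamma_t(z)=\{z':|z'-z|\le2Rh,\ |\pi_t(z'-z)|\le\tau|z'-z|\}.
$$
Call $(t,z)\in\Theta'\times\Sigma$ \textbf{good} if the following three
conditions hold, and \textbf{bad} otherwise:
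\begin{itemize}
\item[(a)] $|B_t(z)-tA_t(z)|\le\tau h/K$;
\item[(b)] every $z'\in\Sigma$ with $|\pi_t(z'-z)|\le h$ satisfies
$|z'-z|\le Rh$;
\item[(c)] $\nu(\Gamma_t(z))\le\tau h/K$.
\end{itemize}

\begin{lemma}\label{bad}
$\int_{\Theta'}\Prob\big((t,X)\text{ is bad}\big)\,dt\le C/K$.
\end{lemma}

\begin{proof}
We apply Chebyshev's inequality three times. For (a), use \eqref{flat}.

If (b) fails, then by \eqref{reg} the set of $z'$ with $|\pi_t(z'-z)|\le2h$
and $|z'-z|\ge Rh/2$ has mass at least $ch$. By \eqref{far}, such pairs
$(t,z)$ contribute at most $CK^2R^{-\alpha}=C/K$.

A point $z'\in\Gamma_t(z)$ with $|z'-z|\le\sqrt\tau\,h$ satisfies
$|\pi_t(z'-z)|\le\tau^{3/2}h$. The other points of $\Gamma_t(z)$ satisfy
$|\pi_t(z'-z)|\le2R\tau h$. Applying \eqref{near} to the first kind and
\eqref{far} to the second, we get
\begin{align*}
\int_{\Theta'}\E\,\nu(\Gamma_t(X))\,dt
&\le CK\tau^{3/2}h+CK^2(R\sqrt\tau)^\alpha R\tau h\\
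&\le CK^2R^2\tau^{\alpha/2}\cdot\tau h=C\tau h/K^2.
\end{align*}
This takes care of (c).
\end{proof}

\noindent\textbf{Turning the needle.}
Let $\Omega$ be the event $\omega_j=\omega_{j+1}=1$. On $\Omega$, changing
the letter $\omega_j$ to $i$ moves $X$ to $X+ha_i$.

\begin{lemma}\label{turn}
Let $z$ be a value taken by $X$ on $\Omega$. Let $T(z)$ be the set of
$t\in\Theta'$ such that $(t,z+ha_i)$ is good for $i=1,2,3$. Then
$|T(z)|\le C/K$.
\end{lemma}

\begin{proof}
Write $A_t=A_t(z)$ and $B_t=B_t(z)$. Changing $\omega_{j+1}$ to $2$ shows
that $z+(h/L,0)\in\Sigma$. The ball of radius $h/L$ about this point lies in
the strip defining $A_t$. So $A_t\ge ch$ by \eqref{reg}.

Let $t,t'\in T(z)$ with $|t-t'|\le\tau$. Suppose that $z'\in\Sigma$ is
counted in exactly one of $A_t,A_{t'}$, or in exactly one of $B_t,B_{t'}$.
Then $|z'-z|\le Rh$, by (b) for $t$ or for $t'$. Whatever the slope, the
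lines bounding the two strips pass through the points $z+ha_i$, $i=1,2,3$,
and one of these lines must cross $z'$ as it turns. That is,
$\pi_s(z'-z-ha_i)=0$ for some $i\le3$ and some $s$ between $t$ and $t'$.
Hence $z'\in\Gamma_t(z+ha_i)$. By (c), both $|A_t-A_{t'}|$ and $|B_t-B_{t'}|$
are at most $3\tau h/K$.

Now (a) and the identity
$$
(t'-t)A_t=(B_t-tA_t)-(B_{t'}-t'A_{t'})+(B_{t'}-B_t)-t'(A_{t'}-A_t)
$$
give $ch|t-t'|\le8\tau h/K$. So $T(z)$ meets every interval of length $\tau$
in a set of diameter at most $C\tau/K$. It remains to cover $[0,1]$ by at
most $2/\tau$ such intervals.
\end{proof}

Permuting the values of $\omega_j$ preserves probability. Hence the
probability that $\Omega$ occurs and $(t,X+ha_i)$ is bad is at most the
probability that $(t,X)$ is bad. Since $\Prob(\Omega)=L^{-2}$, the two lemmas
give
$$
L^{-2}|\Theta'|\le\E\big[|T(X)|;\Omega\big]
+3\int_{\Theta'}\Prob\big((t,X)\text{ is bad}\big)\,dt\le C/K.
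$$
As $|\Theta\setminus\Theta'|\le C/K$, Theorem \ref{exc} follows.\qed

\subsection{The proof of Proposition \ref{farprop}}

We may assume that $\Theta$ is not empty. The idea is that the contribution
of distant pairs to $Q_l$ hardly depends on $l$, while by \eqref{incr} it is
small for some $l$. The change from one scale to the next is described by the
functions
$$
g_{m,t}(s)=\E\,(\Lambda_{m+1}-\Lambda_m)(s+\pi_tY).
$$
They vanish for $|s|>2D$ and satisfy
$|g_{m,t}(s)-g_{m,t'}(s)|\le CL^{2m}|t-t'|$. The following lemma is proved in
Section~\ref{sec:lemma}.

\begin{lemma}\label{smooth}
There is a constant $\beta\in(0,1)$ such that
$\int_\Theta\|g_{m,t}\|_2^2\,dt\le CKL^{-3\beta m}$ for $0\le m<N$.
\end{lemma}

Put $\alpha=\beta/4$ and
$$
\Theta'=\{t\in\Theta:\|g_{m,t}\|_2\le KL^{-\beta m}
\text{ for all }0\le m<N\}.
$$
By Chebyshev's inequality,
$|\Theta\setminus\Theta'|\le\sum_mCL^{-\beta m}/K\le C/K$.

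\medskip\noindent\textbf{Step 1: freezing the direction.}
We claim that, for $0\le m<N$ and $z\in\R^2$,
\begin{equation}\label{freeze}
\int_{\Theta'}|g_{m,t}(\pi_tz)|\,dt\le\frac{CKL^{-\beta m}}{|z|}
\qquad\text{if }|z|\ge4DL^{3m}.
\end{equation}
Only the interval $J=\{t\in[0,1]:|\pi_tz|\le2D\}$ matters, and we may assume
that it contains a point $t_0\in\Theta'$. Writing $z=(x,y)$, we then have
$|x|\le|y|+2D$, so $|y|\ge|z|/4$ and $|J|\le C/|z|$. Replace $g_{m,t}$ by
$g_{m,t_0}$ and substitute $s=x+ty$. This bounds the integral by
$$
\frac{\|g_{m,t_0}\|_1}{|y|}+CL^{2m}|J|^2
\le\frac{C}{|z|}\big(KL^{-\beta m}+L^{-m}\big),
$$
which proves \eqref{freeze}.

\medskip\noindent\textbf{Step 2: passing to the next scale.}
Let $\sigma$ be the first $i\ge1$ with $|Y_i|\ge5DL^{-i}$, or $\infty$ if
there is none. This is the generation at which $Z$ and $Z'$ separate in the
plane. We have
\begin{equation}\label{sigma}
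\sigma>i\ \Longrightarrow\ |Y|<6DL^{-i},\qquad\qquad
\sigma=i\le j\ \Longrightarrow\ |Y_j|\ge4DL^{-i}.
\end{equation}
The first implication and \eqref{near}, used for any one $t\in\Theta$, give
$\Prob(\sigma=i)\le\Prob(\sigma>i-1)\le CKL^{-i}$ for $1\le i\le N$.

Let $F_{i,l}(t)=\E[\Lambda_l(\pi_tY);\sigma=i]$. For $1\le i\le l<N$ put
$m=\lfloor(l-i)/4\rfloor$ and $j=l-m\ge i+3m$. Conditioning on the first $j$
letters of $\omega$ and $\omega'$, we get
$$
F_{i,l+1}(t)-F_{i,l}(t)
=L^j\,\E\big[g_{m,t}\big(\pi_t(L^jY_j)\big);\ \sigma=i\big].
$$
On this event $|L^jY_j|\ge4DL^{j-i}\ge4DL^{3m}$, so \eqref{freeze} applies:
\begin{equation}\label{stable}
\int_{\Theta'}|F_{i,l+1}-F_{i,l}|\,dt
\le CL^j\cdot KL^{-i}\cdot\frac{KL^{-\beta m}}{L^{j-i}}
\le CK^2L^{-\alpha(l-i)}.
\end{equation}

\medskip\noindent\textbf{Step 3: summation.}
Let $1\le r\le k\le M$ and $F_l=\sum_{i\le r}F_{i,l}$. If $\sigma\le r$, then
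$\omega$ and $\omega'$ differ within the first $M$ letters. So
$F_l\le Q_l-Q_{l-M}$ for $l\ge M$, by \eqref{incr}. Summing over
$l=M,2M,\dots,M^2$, we see that for each $t\in\Theta$ one of these $l$ has
$F_l(t)\le K/M$. Hence $F_k\le K/M+\sum_{l=k}^{N-1}|F_{l+1}-F_l|$ on
$\Theta$, and \eqref{stable} yields
\begin{equation}\label{sum}
\int_{\Theta'}F_k\,dt\le K/M+CK^2L^{-\alpha(k-r)}.
\end{equation}

We can now prove \eqref{far}. If $\lambda\le12DL$ it follows from
\eqref{near}, and if $\lambda\delta>D$ the event is empty. Otherwise let $k$
be the largest integer with $L^{-k}\ge2\delta$, and let $r$ be the least
integer with $6DL^{-r}\le\lambda\delta$. Then $1\le r\le k\le M$ and
$L^{k-r}\ge c\lambda$. By \eqref{sigma}, $|Y|\ge\lambda\delta$ implies
$\sigma\le r$, so the probability in \eqref{far} is at most $4L\delta F_k(t)$.
Since $1/M\le\lambda^{-\alpha}$, \eqref{sum} finishes the proof.\qed

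\section{Combinatorial part}\label{sec:comb}

Here we treat the directions that are not exceptional, and then deduce
Theorem~\ref{main}. Fix $\theta$ and write $\ell_n=|\proj_\theta\G_n|$.

\begin{theorem}\label{comb}
If $K\ge1$ and $\|f_N\|_2^2>4K$, then
$\ell_{mN}\le12/K+2e^{-m/(2LK)}$ for all integers $m\ge0$.
\end{theorem}

\begin{proof}
Call a word $w$ with $|w|\le N$ \textbf{crowded} if $f_{|w|}>K$ at some point
of $I_w$. Let $W$ be the set of crowded words with no crowded proper prefix,
and let $\rho=\sum_{w\in W}L^{-|w|}$. Exactly $\rho L^N$ words of length $N$
have a prefix in $W$; call them \textbf{marked}.

We first show that $\rho\ge1/(2LK)$. Choose $0\le k\le N$ for which
$H=\|f_k\|_2^2$ is largest. For $w\in W$ with $|w|\le k$, let $f^w$ be the
part of the sum $f_k$ coming from the words that begin with $w$. It is a
rescaled copy of $f_{k-|w|}$, so $\|f^w\|_2^2\le L^{-|w|}H$.

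Suppose that $f_k(x)>K$, and let $j\le k$ be the first index with $f_j(x)>K$.
At most $LK$ words $u$ of length $j$ have $x\in I_u$. All of them are
crowded, so each has exactly one prefix in $W$. Every word counted in
$f_k(x)$ begins with one of these $u$. Hence $f_k(x)=\sum_wf^w(x)$, with at
most $LK$ nonzero terms, and $f_k(x)^2\le LK\sum_wf^w(x)^2$. At all other
points $f_k^2\le Kf_k$. Integration gives
$$
H\le2K+LK\rho H.
$$
Since $H>4K$, we conclude that $\rho\ge1/(2LK)$.

Next, for $w\in W$ the tripled interval $3I_w$ contains the intervals of more
than $K$ crowded words of length $|w|$. So it contains $I_u$ for at least
$KL^{N-|w|}=KL^N|3I_w|/6$ marked words $u$. Choose a subfamily of the
intervals $3I_w$ that has the same union and covers no point more than twice.
Summing over it counts each marked word at most twice, so
$|\bigcup_{w\in W}3I_w|\le12\rho/K$.

This union covers the projections of all marked discs. Each unmarked word
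contributes to $\G_{N+n}$ a copy of $\G_n$ scaled by $L^{-N}$. Therefore
$$
\ell_{N+n}\le12\rho/K+(1-\rho)\ell_n.
$$
Iterating from $\ell_0=2$ gives $\ell_{mN}\le12/K+2(1-\rho)^m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Work on one of the three arcs. Let $K$ be a large integer and take $N\le K^d$
from Theorem~\ref{exc}. Let $u,v$ be the words formed by the first $N$
letters of $\omega,\omega'$. By \eqref{chart}, the midpoints of $I_u$ and
$I_v$ differ by $L\kappa\,\pi_tY_N$. This is at most $CL^{-N}$ in absolute
value whenever $\Lambda_N(\pi_tY)\ne0$. Each pair $(u,v)$ has probability
$L^{-2N}\le|I_u||I_v|$, so
$$
Q_N(t)\le L^N\iint_{|s-s'|\le CL^{-N}}f_N(s)f_N(s')\,ds\,ds'
\le C_0\|f_N\|_2^2.
$$
If $t\notin\Theta$, we may therefore apply Theorem~\ref{comb} with $K/(4C_0)$
in place of $K$ and with $m=K^2$. As $\ell_n$ decreases, this gives
$\ell_n\le C/K$ for all $n\ge K^{d+2}$. The remaining directions have measure
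at most $C/K$, and there $\ell_n\le2$.

Adding the three arcs, with the largest of their exponents $d$, we get
$\Fav(\G_n)\le C/K$ for $n\ge K^{d+2}$. This is the theorem, with
$p=1/(d+2)$.
\end{proof}

\section{A standard lemma: the proof of Lemma \ref{smooth}}\label{sec:lemma}

We use $\widehat g(\xi)=\int g(s)e^{-2\pi is\xi}\,ds$. For
$\zeta=(\xi,\eta)\in\R^2$ put
$$
\Phi(\zeta)=\frac1L\sum_{l=1}^Le^{-2\pi i\,a_l\cdot\zeta},\qquad
P(\zeta)=\prod_{k\ge1}|\Phi(L^{-k}\zeta)|^2.
$$
Then
$$
\widehat g_{m,t}(\xi)=P(\xi,t\xi)\,\gamma(L^{-m}\xi),\qquad
\gamma(\xi)=\widehat\Lambda(\xi/L)-\widehat\Lambda(\xi),\qquad
\widehat\Lambda(\xi)=\Big(\frac{\sin\pi\xi}{\pi\xi}\Big)^2.
$$
Since $|\sin Lx|\le L|\sin x|$, we have $0\le\gamma\le1$. Also
$\gamma(\xi)\le C\min(\xi^2,\xi^{-2})$.

The function $|\Phi|$ is bounded by
$$
\Psi(\zeta)=\frac1L\big(L-3+|1+e^{-2\pi i\xi}+e^{-2\pi i\eta}|\big)\le1,
$$
which is continuous, $\Z^2$-periodic, and equal to $1$ only on $\Z^2$. Among
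the points $\zeta+v/L$, $v\in\{0,\dots,L-1\}^2$, at most one is at distance
less than $1/(2L)$ from $\Z^2$. So we can fix $q\ge3$ such that
$\sum_v\Psi(\zeta+v/L)^{2q}\le2$ for all $\zeta$.

The product $\Pi_m(\zeta)=\prod_{k=1}^m\Psi(L^{-k}\zeta)^{2q}$ is
$L^m\Z^2$-periodic, and by induction
$$
\int_{[0,L^m]^2}\Pi_m
=\int_{[0,L^{m-1}]^2}\Pi_{m-1}(\zeta)\sum_v\Psi(L^{-m}\zeta+v/L)^{2q}\,d\zeta
\le2^m.
$$
We have $P^q\le\Pi_m$. Substituting $\eta=t\xi$ and summing over squares of
side $L^m$, we obtain
\begin{align*}
\int_0^1\!\int_\R(\widehat g_{m,t})^q\,d\xi\,dt
&\le\int_{|\eta|\le|\xi|}\Pi_m(\zeta)\,\frac{\gamma(L^{-m}\xi)}{|\xi|}\,d\zeta\\
&\le\frac C{L^m}\int_{\R^2}\frac{\Pi_m(\zeta)\,d\zeta}{(1+L^{-m}|\zeta|)^3}
\le C\Big(\frac2L\Big)^m.
\end{align*}
For $t\in\Theta$ and $m<N$ we also have
$\int\widehat g_{m,t}=g_{m,t}(0)=Q_{m+1}(t)-Q_m(t)\le K$. Since
$\widehat g_{m,t}\ge0$, Plancherel's theorem and H\"older's inequality give
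$$
\|g_{m,t}\|_2^2\le K^{\frac{q-2}{q-1}}
\Big(\int_\R(\widehat g_{m,t})^q\,d\xi\Big)^{\frac1{q-1}}.
$$
Integrating over $\Theta$ and using H\"older's inequality once more, we get
$\int_\Theta\|g_{m,t}\|_2^2\,dt\le CK(2/L)^{m/(q-1)}$. As $L\ge3$, this is
Lemma~\ref{smooth}, with $\beta$ defined by
$L^{-3\beta}=(2/L)^{1/(q-1)}$.\qed

\section{Discussion}

Bond and Volberg connected power estimates with a regularity of the zeros of
the exponential sum, which they called analytic tiling, and they observed
that it can fail for five discs. Theorem~\ref{main} shows that a power
estimate does not require it. In the proof above $\Phi$ is only bounded from
above, so its zeros do no harm.

The triangle of centers was used twice: it gave the periodic majorant $\Psi$,
and it gave the three needles of Lemma~\ref{turn}. No separation of the discs
was needed, because \eqref{near} in a single exceptional direction already
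limits the number of pairs that are close in the plane.

We made no attempt to optimize $p$, and the value produced by the proof is
small. For special sets the methods of \cite{NPV,M,MU} give much better
exponents. We do not know whether every $p<1$ is admissible in
Theorem~\ref{main}.

\end{document}
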